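\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\Op}{\mathcal O_p}
\newcommand{\wF}{\widehat F}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title{On the concordance of odd-dimensional links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
J.~Levine classified knots of odd dimension at least three up to concordance. The corresponding problem for links has been open. We show that such a link, with group $\pi$, is slice if and only if the rational Blanchfield form of its $\pi/\pi_\omega$-cover is metabolic. It follows that, in these dimensions, the concordance group of disk links with at least two components is $\Z^\infty\oplus(\Z/2)^\infty\oplus(\Z/4)^\infty\oplus(\Z/8)^\infty$.
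\end{abstract}

\maketitle

\section{Introduction}

Let $\pi$ be the group of a link and $\pi_\omega$ the intersection of its lower central series. In \cite{M} Milnor asked what information can be extracted from transfinite quotients such as $\pi/\pi_\omega$. The first proposals were homotopy classes. Let $F$ be the free group on $x_1,\dots,x_m$ and $\wF=\lim F/\gamma_i(F)$. Orr's invariant \cite{O} lies in a homotopy group of the mapping cone $K_\omega$ of $K(F,1)\to K(\wF,1)$, and Levine's refinement \cite{L2} replaces $\wF$ by the algebraic closure of $F$. Farjoun and Mikhailov \cite{FM} showed that $\pi_3(K_\omega)$ is infinitely generated, and left open whether links produce any of its nonzero elements. Behind these constructions stands the problem of classifying links up to concordance. The aim of this paper is to solve that problem in odd dimensions greater than one. The complete invariant does come from $\pi/\pi_\omega$, but it is a hermitian form.

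A link is a smooth oriented submanifold $L\subset S^{n+2}$ with $m$ ordered components, each homeomorphic to $S^n$. It is \emph{slice} if its components bound disjoint smooth submanifolds of $D^{n+3}$ homeomorphic to disks. Let $n=2q-1\geq3$. Knots were classified by Levine \cite{L1}: a knot is slice if and only if its Seifert form, or equivalently its Blanchfield form \cite{Kea}, is metabolic. Boundary links were classified up to the finer relation of boundary concordance by Cappell and Shaneson \cite{CS2}, Ko \cite{Ko}, Mio \cite{Mio} and Sheiham \cite{Sh}. However, Cochran and Orr \cite{CO} showed that not all links are concordant to boundary links. For general links Le Dimet \cite{LD} constructed an exact sequence, whose terms involve the Vogel localization of a wedge of circles and its homology surgery groups. These terms were not computed. Signature obstructions were found in \cite{L3,Fr,L4}, and the classification is recorded as an open problem in \cite[\S1.1]{Sh}.

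Let $E$ be the exterior of $L$ and put $P=\pi/\pi_\omega$. A choice of meridians embeds $P$ in $\wF$, and $\Q P$ lies in a canonical division ring $\D$. Linking numbers in the $P$-cover of $E$ define the Blanchfield form
$$
\Bl(L)\colon H_q(E;\Q P)\times H_q(E;\Q P)\to \D/\Q P .
$$
It is called \emph{metabolic} if some submodule equals its own annihilator. For a knot, $P=\Z$ and this is the usual rational Blanchfield form. The following is the main result.

\begin{thm}\label{main}
Let $L\subset S^{2q+1}$ be any link, with $q\geq2$. Then $L$ is slice if and only if $\Bl(L)$ is metabolic. In that case the slice disks can be chosen so that their complement has fundamental group $\pi/\pi_\omega$.
\end{thm}

Links cannot be added, but disk links can. Their concordance classes form Le Dimet's group $\mathcal C_{n,m}$, recalled in Section 4.

\begin{thm}\label{group}
Let $n\geq3$ be odd. The Blanchfield form embeds $\mathcal C_{n,m}$ in a direct sum of Witt groups of finite-dimensional division algebras with involution over $\Q$. For $m\geq2$,
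$$
\mathcal C_{n,m}\cong\Z^\infty\oplus(\Z/2)^\infty\oplus(\Z/4)^\infty\oplus(\Z/8)^\infty ,
$$
where the exponents denote countable direct sums.
\end{thm}

Theorem \ref{two} says exactly when two given links are concordant. We do not describe the image of the embedding, and we obtain no classification of links in $S^3$.

There are two main difficulties. First, slice disks enlarge $P$ to an unknown group $P'$, and they only show that $\Bl(L)$ becomes metabolic over $P'$. We prove that simple torsion modules remain simple under such an enlargement, so that no Witt class is lost. Second, surgery needs an integral lagrangian, and $\Z P$ is in general neither noetherian nor of global dimension two. We prove a Gauss lemma for it. For free groups, the theory of torsion modules is due to Cohn \cite{Co}, and its use for links to Farber \cite{Fa} and Sheiham \cite{Sh}. Our Gauss lemma imitates Langton's elementary modifications \cite{La}, and the last step is homology surgery as in \cite{CS1}.

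Both arguments need the structure of finitely generated subgroups of $\wF$, including the case of Baumslag's parafree conjecture stated in Proposition \ref{acyclic}. This material is auxiliary and we claim no priority for it. We prove it in Section 2 because we know of no published proof. It rests on Kielak's fibring theorem \cite{Ki} and on the use of pro-$p$ derivations as in \cite{J2}. For related results, which assume cohomological dimension two, see \cite{Fi2,FLS}.

\section{Preliminaries}

Throughout, $G$ is a nontrivial finitely generated subgroup of $\wF$ and $k$ is a prime field. Modules are left modules and matrices act on rows. A \emph{finite} chain complex is a bounded complex of finitely generated free modules.

\subsection{Division rings and Novikov rings}
The group $G$ is residually torsion-free nilpotent, hence bi-orderable. Let $k((G))$ be the Malcev--Neumann division ring of series with well-ordered support, and let $\D=\D_{kG}$ be the division subring generated by $kG$. If $H$ has finite index in $G$, then $\D_{kG}=kG\otimes_{kH}\D_{kH}=\D_{kH}\otimes_{kH}kG$. We use the following theorems of Hughes \cite{Hu} and Jaikin-Zapirain \cite{J1}.
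\begin{enumerate}
\item[(D1)] Suppose that $kG$ lies in a division ring in which, for every subgroup $H$, representatives of distinct cosets of $H$ are linearly independent over the division ring generated by $kH$. Then the division ring generated by $kG$ is isomorphic to $\D$ over $kG$.
\item[(D2)] Let $G_i$ be a descending chain of normal subgroups with trivial intersection and torsion-free nilpotent quotients. The rank over $\D$ of a matrix over $kG$ is the limit of its ranks over the Ore division rings of $k[G/G_i]$.
\end{enumerate}
By (D1), $\D$ does not depend on the order, and the involution $g\mapsto g^{-1}$ extends to $\D$.

\begin{lemma}\label{aug}
A square matrix over $kG$ with invertible augmentation is invertible over $\D$. If $C$ is a finite complex and $k\otimes_{kG}C$ is acyclic, then $\D\otimes_{kG}C$ is acyclic.
\end{lemma}

\begin{proof}
The powers of the augmentation ideal of $k[G/G_i]$ intersect in zero, so the matrix is injective over this Ore domain. Now use (D2). For the second statement, lift a contraction of $k\otimes C$ to a map $s$ on $C$. Then $\partial s+s\partial$ is null-homotopic and invertible over $\D$.
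\end{proof}

For a subgroup $H=N\rtimes\langle t\rangle$, the Novikov rings are the rings of twisted Laurent series $\N^\pm=kN((t^{\pm1}))$. Both $\N^\pm$ and $\D_{kH}$ lie in the division ring $\D_{kN}((t^{\pm1}))$. We say that a finite complex $C$ \emph{fibres over} $H$ if $H$ has finite index in $G$ and both complexes $\N^\pm\otimes_{kH}C$ are acyclic. In that case $C$ is homotopy equivalent over $kN$ to a bounded complex of finitely generated projective modules \cite{R,HS}.

The group $\wF$ embeds in the free pro-$p$ group $\wF_p$, whose open subgroups have torsion-free abelianization. Intersecting with the Frattini series shows that $G$ is residually finite rationally solvable (RFRS). The following theorem holds for all nontrivial finitely generated RFRS groups. It is due to Kielak \cite{Ki} for $k=\Q$; see \cite{J1,Fi1} for all fields.

\begin{thm}\label{kielak}
Every finite $\D$-acyclic complex over $kG$ fibres over some subgroup $H=N\rtimes\langle t\rangle$.
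\end{thm}

\subsection{Completions}
Let $I\subset kG$ be the augmentation ideal. Every derivation from $G$ to $\D$ is the composite of
$$
d\colon G\to\D\otimes_{kG}I,\qquad d(g)=1\otimes(g-1),
$$
with a $\D$-linear map. In the next lemma $p$ is the characteristic of $k$ if that is positive, and any prime otherwise.

\begin{lemma}\label{der}
\textup{(a)} If $G$ lies in an open subgroup $U\subset\wF_p$, and $a_1,\dots,a_r\in G$ are part of a basis of $U$, then the $d(a_j)$ are linearly independent over $\D$.

\textup{(b)} A finitely generated subgroup of $G$ on which $d$ is inner is cyclic.
\end{lemma}

\begin{proof}
(a) Consider the completed group algebra of $U/\gamma_i(U)$, over $\Z_p$ if $k=\Q$ and over $\Fp$ otherwise. It is a noetherian domain \cite{AB}. Let $Q_i$ be its division ring of fractions; it contains $k[G/G\cap\gamma_i(U)]$. By (D2), matrices over $kG$ have the same rank over a nonprincipal ultraproduct $\mathcal E$ of the $Q_i$ as over $\D$. Hence $\D$ embeds in $\mathcal E$ over $kG$ \cite[Ch.~7]{Co}. Since $U$ is free, there are continuous derivations from $U$ to the completed group algebras with $\delta_j(a_l)=1$ for $l=j$ and $0$ otherwise. They give derivations $G\to\mathcal E$ with the same values. So the $d(a_j)$ are independent over $\mathcal E$, and hence over $\D$.

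(b) Suppose that $a,b\in G$ do not commute. They are a basis of the closed subgroup of $\wF_p$ that they generate. By the pro-$p$ version of M.~Hall's theorem \cite{Lu}, they are part of a basis of an open subgroup $U$. Put $H=G\cap U$. By (a) there is a derivation $H\to\D_{kH}$ with $a\mapsto0$ and $b\mapsto1$. It is not inner on $\langle a,b\rangle$, since $a-1$ is invertible. By Shapiro's lemma its class comes from $H^1(G;\D_{kG})$ by restriction and projection. Thus $d$ is not inner on $\langle a,b\rangle$.

It remains to exclude $\Z^2\subset\wF$. Such a subgroup would have a basis whose leading terms in the free Lie ring $\bigoplus\gamma_i(F)/\gamma_{i+1}(F)$ are linearly independent. These have nonzero bracket, a contradiction.
\end{proof}

Call a finitely generated module $J$ \emph{fractional} if
$$
(kG)^s\subset J\subset\D^s\qquad\text{and}\qquad \D\otimes_{kG}\bigl(J/(kG)^s\bigr)=0 .
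$$
Every finitely generated submodule $J$ of $\D$ is isomorphic to a fractional module: it embeds in $\D\otimes J$, and it contains a basis of this vector space. In particular this applies to $I$.

\begin{prop}\label{free}
Let $C$ be a finite $\D$-acyclic complex and $J$ a fractional module. Then $C$ fibres over a subgroup $H=N\rtimes\langle t\rangle$ such that $N$ is a free group and $J/(kG)^s$ is finitely generated and free over $kN$.
\end{prop}

\begin{proof}
The module $J/(kG)^s$ is a quotient of the cokernel of a square matrix that is invertible over $\D$. Choose such matrices for $J$ and for $I$, add them to $C$ as two-term complexes, and apply Theorem \ref{kielak}.

Over $kH$ we have $(kH)^r\subset J\subset\D_{kH}^r$, where $r=s[G:H]$. Modulo $(kH)^r$, the module $J$ is generated by the rows of a matrix $V$ such that $AV$ has entries in $kH$, for a matrix $A$ over $kH$ that is invertible over $\N^\pm$. Therefore
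\begin{equation}\label{nov}
(kH)^r\subset J\subset(\N^+)^r,
\end{equation}
and $J/(kH)^r$ is finitely generated over $kN$. The same holds for $I$. In particular we can write $d|_N=\sum_jd_jt^j$, where the $d_j$ are derivations into a free $kN$-module.

Suppose that $N_0\subset N$ is finitely generated and one-ended. Then $H^1(N_0;kN)=0$, so every $d_j$ is inner on $N_0$. Also $d_j$ vanishes on $N_0$ for $j\ll0$. Hence $d(a)=(a-1)v$ for all $a\in N_0$, with a fixed vector $v$ over $\N^+$. Taking $a\neq1$ shows that $v$ has entries in $\D_{kH}$. This contradicts Lemma \ref{der}(b). By Stallings' theorem on ends and Grushko's theorem, $N$ is locally free. Thus $kN$ is a semifir \cite{Co}: finitely generated submodules of free modules are free, of well-defined rank.

By \eqref{nov}, $J/(kH)^r$ is a finitely generated submodule of a countable product of copies of $kN$ modulo their direct sum. Lift $e$ generators to the product, and let $c_0,c_1,\dots$ be the columns of their coordinates. The module of relations is the union of the modules
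$$
Y_l=\{u\in(kN)^e: uc_j=0\text{ for all }j\geq l\}.
$$
The annihilator of finitely many columns is a direct summand of $(kN)^e$, and chains of direct summands have length at most $e$. So each $Y_l$ is a direct summand, and so is their union. Hence $J/(kH)^r$ is free over $kN$.

Applied to $I$, this shows that $I$ is free over $kN$. So $N$ has cohomological dimension at most one over $k$, and it is free by the Stallings--Swan theorem \cite{Sw}.
\end{proof}

\begin{prop}\label{hyp}
The group $G$ is hyperbolic and has cohomological dimension at most two. Its finitely generated subgroups are quasiconvex and closed in the profinite topology.
\end{prop}

\begin{proof}
Since $G$ is torsion-free, it suffices to prove this for the free-by-cyclic subgroup $H$ of Proposition \ref{free}. The bound on the dimension is clear.

Linton \cite{Li} proved that a finitely generated mapping torus of a free group is relatively hyperbolic and locally relatively quasiconvex, with respect to a collection of mapping tori of finitely generated free groups. The mapping torus of an injective endomorphism of a nontrivial finitely generated free group is not cyclic. It is also $\D$-acyclic, since its chain complex is the cone of a map of the form $1-tT$, which is invertible over $\N^+$. By Lemma \ref{der}(b), such a group does not embed in $\wF$. Hence $H$ is hyperbolic and locally quasiconvex.

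By \cite{FH}, $H$ is an HNN extension of a finitely generated free group over finitely generated subgroups. So it has a quasiconvex hierarchy and is virtually compact special \cite{Wi}. Its quasiconvex subgroups are therefore closed \cite{HW}.
\end{proof}

In particular $G$ has a finite classifying space $BG$ of dimension at most three. The Farrell--Jones conjectures hold for hyperbolic groups \cite{BLR,BL}. Thus finitely generated projective modules over $kG$ and $\Z G$ are stably free, and the assembly map $H_*(BG;\mathbb L(\Z))\to L_*(\Z G)$ is an isomorphism, for every decoration.

We call a $kG$-module \emph{torsion} if it is the cokernel of a square matrix that is invertible over $\D$. Equivalently, it is finitely presented, has projective dimension at most one, and is annihilated by $\Tor_*^{kG}(\D,-)$.

\begin{lemma}\label{tors}
\textup{(a)} A module is torsion if and only if its restriction to a given subgroup of finite index is torsion.

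\textup{(b)} A module over a nontrivial finitely generated subgroup of $G$ is torsion if and only if the induced $kG$-module is torsion.

\textup{(c)} If $N\rtimes\langle t\rangle$ has finite index in $G$, then every $kG$-module that is finitely generated and free over $kN$ is torsion. In particular $J/(kG)^s$ is torsion for every fractional module $J$.
\end{lemma}

\begin{proof}
In (a) and (b), finite presentation and the vanishing of $\Tor$ pass in both directions. So does projective dimension: in (a) because $kG$ has finite global dimension, and in (b) because a module is a direct summand of the restriction of its induced module. In (c), the module is presented over $k[N\rtimes\langle t\rangle]$ by $t-T$, for a square matrix $T$ over $kN$. This is invertible over $\N^-$.
\end{proof}

\subsection{The homology of $\pi/\pi_\omega$}
Call $P$ \emph{admissible} if $F\subset P\subset\wF$ and $P$ is finitely generated and normally generated by $F$. Two admissible groups generate an admissible group.

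Let $\pi$ be the fundamental group of the exterior of a link of dimension at least two, of a concordance between such links, or of a system of slice disks. Then $H_2(\pi)=0$. By Stallings' theorem \cite{St}, a meridian homomorphism $F\to\pi$ induces isomorphisms on the finite lower central quotients. It therefore identifies $\pi/\pi_\omega$ with an admissible group.

\begin{prop}\label{acyclic}
If $P$ is admissible, then $BF\to BP$ is an integral homology equivalence.
\end{prop}

\begin{proof}
Clearly the $x_i$ are a basis of $H_1(P)$. Put $s=\dim\D\otimes I$, so that $s\geq m$ by Lemma \ref{der}(a). By Lemma \ref{tors}(c) there is a resolution
\begin{equation}\label{res}
0\to(kP)^e\to(kP)^{s+e}\to I\to0 .
\end{equation}
Hence $m-\dim H_2(P;k)=s$. So $H_j(P;k)=0$ for all $j\geq2$ and all prime fields $k$.
\end{proof}

\begin{remark}
This explains why we do not use homotopy classes. Orr's class of a link factors through the mapping cone of $BF\to BP$, which is contractible. On the other hand $H_j(\wF)=0$ for $j\geq3$, by Proposition \ref{hyp}. So $K_\omega$ is a Moore space, and the group $\pi_3(K_\omega)$ of \cite{FM} is the value of Whitehead's quadratic functor on $H_2(\wF)$. None of its nonzero elements comes from a link.
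\end{remark}

\section{Proof of Theorem \ref{main}}

We first show that torsion modules over $kG$ behave like those over $k[t^{\pm1}]$. This depends on local quasiconvexity; the corresponding statement for $\Z^2$ is false.

\subsection{Torsion modules and linking forms}

\begin{prop}\label{abelian}
The homology modules of a finite $\D$-acyclic complex over $kG$ are torsion. Kernels and cokernels of maps between torsion modules are torsion. In the resulting abelian category every object has finite length, and every simple object has a finite-dimensional endomorphism algebra over $k$.
\end{prop}

\begin{proof}
By Proposition \ref{free}, the complex fibres over some $H=N\rtimes\langle t\rangle$ with $N$ free. Let $T$ be one of its homology modules. Since $kN$ is a semifir, $T$ is finitely presented over $kN$. We claim that it is free over $kN$.

Write $T=\Ind_{N_0}^NT_0$, with $N_0\subset N$ finitely generated. Since $N_0$ is quasiconvex in $H$, there are only finitely many double cosets $N_0hN_0$ with $N_0\cap hN_0h^{-1}\neq1$ \cite{GMRS}. Choose $j$ such that none of them lies in $Nt^j$, and put $N_j=t^jN_0t^{-j}$. Then $N_0$ acts freely on $N/N_j$. As $t$ acts on $T$, we also have $T=\Ind_{N_j}^N(t^jT_0)$. Hence $T$ is free over $kN_0$, and its direct summand $T_0$ is projective over $kN_0$. So $T$ is projective, hence free, over $kN$. By Lemma \ref{tors}(c), $T$ is torsion.

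The kernel and cokernel of a map of torsion modules are the homology modules of a mapping cone, so they are torsion.

Now let $T$ be torsion, and choose $H$ as above for its presentation. Every torsion quotient $T'$ of $T$ has $\N^\pm\otimes_{kH}T'=0$, so its square presentation matrix is invertible over $\N^\pm$. By the claim, $T'$ is finitely generated and free over the same ring $kN$. Ranks decrease strictly along a chain of proper quotients, which bounds the length of $T$. If $T$ is simple, then the division algebra $\End(T)$ acts, necessarily faithfully, on the nonzero finite-dimensional space $k\otimes_{kN}T$.
\end{proof}

From now on, ``simple'' and ``semisimple'' refer to this category. If $C$ is as in the proposition and $kG\to R'$ is a ring homomorphism, there are K\"unneth sequences
\begin{equation}\label{kun}
0\to R'\otimes H_j(C)\to H_j(R'\otimes C)\to\Tor_1(R',H_{j-1}(C))\to0 .
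\end{equation}
In particular, if $k\otimes C$ is acyclic, then the presentation matrices of the $H_j(C)$ have invertible augmentation.

Let $R=\Q G$, and fix $q\geq2$. The dual of a torsion module is
$$
T^\vee=\Hom_R(T,\D/R)=\Ext^1_R(T,R),
$$
made a left module by the involution. It is presented by the conjugate transpose matrix, and we obtain an exact duality that commutes with induction. A \emph{linking form} is a $(-1)^{q+1}$-hermitian isomorphism $T\to T^\vee$. A \emph{lagrangian} is a submodule equal to its annihilator.

Annihilators are automatically torsion. Indeed, the image of a map $T\to\D/R$ is torsion by Lemma \ref{tors}(c), hence so is its kernel, and $T$ has finite length.

Let $W(G)$ be the Witt group of linking forms. We use the standard theory of forms in a category of finite length \cite{QSS}. Every class has a representative with no nonzero isotropic subobject, and this \emph{anisotropic} form is semisimple. A form represents zero if and only if it is metabolic. Finally,
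\begin{equation}\label{witt}
W(G)\cong\bigoplus_S W^{\pm}(\End S).
\end{equation}
Here $S$ runs through the self-dual simple objects, and each summand is a Witt group of hermitian or skew-hermitian forms.

\subsection{Enlarging the group}
In this paragraph $P\subset P'$ are admissible groups.

\begin{lemma}\label{mal}
If $g\in P'\setminus P$, then $P\cap gPg^{-1}=1$.
\end{lemma}

\begin{proof}
Every nontrivial element of the torsion-free hyperbolic group $P'$ is a power of an element $a$ whose centralizer is $\langle a\rangle$. It suffices to show that such an $a$ has at most one finite orbit in $P'/P$, and that this orbit is a point.

Let $p$ be a prime and $R=\Fp P'$. The augmentation kernel $\Delta$ of $\Fp[P'/P]$ equals $H_1(BP',BP;R)$. By Propositions \ref{acyclic} and \ref{abelian}, Lemma \ref{aug} and \eqref{kun}, we have $\Delta=R^e/R^eA$ for a matrix $A$ with invertible augmentation.

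The subgroup $\langle a\rangle$ is a centralizer in a residually-$p$ group, so it is closed in the pro-$p$ topology. Hence the right module $R/(a-1)R$ embeds in a product of permutation modules of finite $p$-groups. It follows that $A$ acts injectively on $(R/(a-1)R)^e$. If $(a-1)v=wA$ with $v,w\in R^e$, we get $w=(a-1)w'$, and then $v=w'A$. Thus $a$ fixes no nonzero element of $\Delta$.

Two finite orbits of $a$ would give such an element, as a combination of their orbit sums. So would one finite orbit of size divisible by $p$. Since $p$ is arbitrary, the lemma follows.
\end{proof}

\begin{prop}\label{induct}
Induction from $\Q P$ to $\Q P'$ is fully faithful on torsion modules and sends simple objects to simple objects. The map $W(P)\to W(P')$ is the inclusion of a subset of the summands in \eqref{witt}. In particular it is injective.
\end{prop}

\begin{proof}
By Lemma \ref{mal}, the restriction of $\Ind T$ to $P$ is the direct sum of $T$ and a free module. A torsion module has no nonzero map to a free module. Hence induction is fully faithful.

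Let $S$ be simple and $S'=\Ind_P^{P'}S$. Choose a torsion submodule $Z\subset S'$ such that $S'/Z$ is simple. For a subgroup $V$ of finite index in $P'$ that contains $P$, put
$$
Z_V=\ker(\Ind_P^VS\to S'/Z),\qquad Z^V=\Ind_V^{P'}Z_V\subset Z .
$$
These modules are torsion, by Lemma \ref{tors} and Proposition \ref{abelian}. The submodules $Z^V$ decrease with $V$. Since $S'$ has finite length, there is a $V$ with $Z^{V'}=Z^V$ for all such subgroups $V'\subset V$.

An element of $Z^V$ has finitely many nonzero components in the decomposition $S'=\bigoplus_{gP}gS$. By Proposition \ref{hyp}, $P$ is closed in the profinite topology, so the corresponding cosets remain distinct modulo some $V'\subset V$. Since the element lies in $Z^{V'}$, each of its components lies in $Z$. Therefore
$$
Z^V=\Ind_P^{P'}(Z\cap S).
$$
By Lemma \ref{tors}(b), $Z\cap S$ is torsion. It is a proper submodule of $S$, so it is zero. Hence $Z_V=0$, and $\Ind_P^VS$ embeds in $S'/Z$.

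Let $V_0\subset V$ be a normal subgroup of finite index in $P'$. The socle of $S'/Z$ over $V_0$ is a nonzero $P'$-invariant torsion submodule, so $S'/Z$ is semisimple over $V_0$. The same is then true of $\Ind_P^VS$, and of $S'$, which is the sum of its translates. Averaging projections over $P'/V_0$ shows that $S'$ is semisimple over $P'$. But $\End(S')=\End(S)$ is a division ring. So $S'$ is simple.

The last assertions follow, since induction preserves duality, endomorphism rings and the non-isomorphism of simple objects.
\end{proof}

\subsection{A Gauss lemma}
For a prime $p$ put
$$
\Op=\varprojlim\ (\Z/p^e)((G)).
$$
This ring is $p$-adically complete and has no $p$-torsion, and $\Op/p=\Fp((G))$. So every nonzero element is a power of $p$ times a unit, and $\Op[1/p]$ is a division ring. The series supported on a subgroup form a division subring. By (D1), $\Op[1/p]$ therefore contains $\D_{\Q G}$. A square matrix over $\Z G$ is invertible over $\Op$ if and only if it is invertible over $\D_{\Fp G}$.

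\begin{prop}\label{gauss}
Let $B$ be the cokernel of a square matrix over $\Z G$ whose augmentation is invertible over $\Z$. Let $B\otimes\Q\to T$ be a surjection onto a torsion $\Q G$-module. Then the image of $B$ in $T$ is finitely presented and has projective dimension at most one over $\Z G$.
\end{prop}

\begin{proof}
By a \emph{model} we mean a finitely presented $\Z G$-module $\Lambda$ of projective dimension at most one, with an isomorphism $\Lambda\otimes\Q\cong T$. It is the cokernel of a square matrix that is invertible over $\D_{\Q G}$. Models exist, by clearing denominators. Put
$$
\ell(\Lambda)=\sum_p\operatorname{length}_{\Op}(\Op\otimes_{\Z G}\Lambda).
$$
Each term is finite. Almost all terms vanish, because $\D_{\Q G}$ lies in the division ring $\bigcup_e\Z[1/e]((G))$.

Suppose that $\Lambda$ maps onto an $\Fp G$-module $J$ that is fractional or torsion, with kernel $\Lambda'$. By Lemma \ref{tors}(c), $J$ has a finite free resolution of length one over $\Fp G$, hence of length two over $\Z G$. So $\Lambda'$ is again a model. Moreover
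$$
\Tor_1^{\Z G}(\Op,J)=\Tor_1^{\Fp G}(\Fp((G)),J)=0,
$$
and the other primes are unaffected. Hence
\begin{equation}\label{length}
\ell(\Lambda')=\ell(\Lambda)-\dim(\D_{\Fp G}\otimes J).
\end{equation}

If $\ell(\Lambda)>0$, there is a nonzero map $\Lambda\to\D_{\Fp G}$ for some $p$. Its image is isomorphic to a nonzero fractional module, so its kernel is a model with smaller $\ell$. Thus there is a model with $\ell(\Lambda)=0$. Its presentation matrix is invertible over every $\D_{\Fp G}$. So each $\Lambda/p$ is a torsion $\Fp G$-module, and $\Lambda$ embeds in $T$. After rescaling, $\Lambda$ contains the image of $B$. The quotient $Y$ of $\Lambda$ by this image is killed by a positive integer $e$.

If $e>1$, let $p$ be a prime dividing $e$. The module $B/p$ is torsion by Lemma \ref{aug}. So $Y/p$, the cokernel of $B/p\to\Lambda/p$, is torsion by Proposition \ref{abelian}. By \eqref{length}, the kernel of $\Lambda\to Y/p$ is a model with $\ell=0$. It contains the image of $B$, and the new quotient $pY$ is killed by $e/p$. By induction, the image of $B$ is itself a model.
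\end{proof}

\subsection{The Blanchfield form}
Let $P$ be admissible and $R=\Q P$. Consider connected finite CW-complexes $Y$, with a map to $BP$, such that
\begin{equation}\label{star}
H_j(Y;\Q)\to H_j(P;\Q)\text{ is an isomorphism for }j\leq q+1 .
\end{equation}

\begin{lemma}\label{uct}
If \eqref{star} holds, then $H_q(Y;R)$ is torsion, and there is a natural isomorphism $H^{q+1}(Y;R)\cong H_q(Y;R)^\vee$.
\end{lemma}

\begin{proof}
Let $C=C_*(BP,Y;R)$. Since $q\geq2$ and $P$ has cohomological dimension at most two,
$$
H_q(Y;R)=H_{q+1}(C),\qquad H^{q+1}(Y;R)=H^{q+2}(C).
$$
The complex $\Q\otimes C$ is exact in degrees at most $q+2$. Let $C'\subset C$ agree with $C$ in these degrees and vanish above degree $q+3$. In degree $q+3$, let it be spanned by cells whose boundaries form a basis of the $(q+2)$-cycles of $\Q\otimes C$. Then $\Q\otimes C'$ is acyclic, so all $H_j(C')$ are torsion. Hence $H_{q+1}(C)=H_{q+1}(C')$ is torsion, and $H^{q+2}(C')$ is its dual by universal coefficients.

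The map $H^{q+2}(C)\to H^{q+2}(C')$ is injective. Its cokernel embeds in $H^{q+3}(C/C')$, which is a submodule of a free module. So the cokernel is zero. The resulting isomorphism writes a cocycle as the coboundary of a $\D$-valued cochain, and evaluates that cochain on $q$-cycles modulo $R$. It is therefore natural.
\end{proof}

If a closed oriented $(2q+1)$-manifold $M$ satisfies \eqref{star}, Poincar\'e duality now gives a linking form $\Bl(M)$ on $H_q(M;R)$. As usual, it is computed by intersecting one cycle with a $\D$-chain bounded by the other.

For a link $L$, let $M_L$ be obtained from $E$ by attaching $m$ copies of $D^{2q}\times S^1$. This does not change $\pi_1$ or $H_q(-;R)$, and $H_j(M_L)=0$ for $2\leq j\leq2q-1$. So \eqref{star} holds with $P=\pi/\pi_\omega$, and $\Bl(M_L)=\Bl(L)$. Using a larger admissible group replaces this form by the induced one.

\begin{lemma}\label{lagr}
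Let $U$ be a compact oriented $(2q+2)$-manifold over $BP$. If $U$ and the components of $\partial U$ satisfy \eqref{star}, then $\Bl(\partial U)$ is metabolic.
\end{lemma}

\begin{proof}
Let $i\colon H_q(\partial U;R)\to H_q(U;R)$. Poincar\'e duality identifies $\ker i$ with the image of $H^{q+1}(U;R)\to H^{q+1}(\partial U;R)$. By Lemma \ref{uct} this is the image of $i^\vee$. By exactness of duality, it consists of the maps that vanish on $\ker i$.
\end{proof}

\begin{lemma}\label{comp}
If $\Bl(L)$ is metabolic, then each component $L_i$ is a slice knot.
\end{lemma}

\begin{proof}
Map $R$ to $R'=\Q[t^{\pm1}]$ by $x_i\mapsto t$ and $x_j\mapsto1$ for $j\neq i$. A matrix with injective augmentation is injective over $R'$. So $H_j(P;R')=0$ for $j\geq2$, by \eqref{res}. Applying \eqref{kun} to the complex $C'$ above gives
$$
H_q(E;R')=R'\otimes_R H_q(E;R),
$$
compatibly with Poincar\'e duality.

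Let $0\to T\to H_q(E;R)\to T^\vee\to0$ be the exact sequence of a lagrangian. The middle term has zero coinvariants. Hence $T^\vee$, and with it $T$, has a presentation matrix with invertible augmentation. So the sequence stays exact over $R'$, and the form on $H_q(E;R')$ is metabolic.

The exterior $E_i$ of $L_i$ is obtained from $E$ by adding cells of dimensions $2$ and $2q+1$. Hence $H_q(E;R')\to H_q(E_i;R')$ is injective with torsion-free cokernel. It is thus an isomorphism, and it preserves linking numbers. So the rational Blanchfield form of $L_i$ is metabolic, and $L_i$ is slice by \cite{L1,Kea}.
\end{proof}

\subsection{Proof of the main theorem}
Put $P=\pi/\pi_\omega$. Suppose first that $L$ is slice, and let $X$ be the exterior of the disks. The admissible quotient $P'$ of $\pi_1(X)$ contains $P$, and $\partial X=M_L$. By Lemma \ref{lagr}, $\Bl(L)$ vanishes in $W(P')$. By Proposition \ref{induct} it vanishes in $W(P)$, so it is metabolic.

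Conversely, suppose that $\Bl(L)$ is metabolic.

\smallskip
\noindent\emph{A null-bordism.}
By Lemma \ref{comp}, the components bound disks $\Delta_i\subset D^{2q+2}$, which may meet each other. Attach disjoint copies of their tubular neighbourhoods to a collar of $S^{2q+1}$. The result immerses in the ball, so it is framed. Its inner boundary is
$$
M=E\cup\coprod_i(\Delta_i\times S^1),
$$
a smoothing of $M_L$. By Proposition \ref{acyclic}, the $m$ maps $BP\to S^1$ dual to the meridians embed $\Omega_*^{fr}(BP)$ in $\bigoplus_i\Omega_*^{fr}(S^1)$. Over the $i$-th circle, the handles $\Delta_j\times D^2$ with $j\neq i$ give a framed bordism from $M$ to $M_{L_i}$, and $M_{L_i}$ bounds the exterior of $\Delta_i$. Hence $M$ bounds a framed manifold $X_0$ over $BP$.

By surgery in the interior we make $X_0\to BP$ $(q+1)$-connected. Proposition \ref{acyclic}, the relative Hurewicz theorem and duality then show the following. The only homology of $X_0$ above degree one is $H_{q+1}(X_0)$. This group is free abelian, its intersection form is unimodular, and its elements are spherical.

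Choose $r$ maps $S^{q+1}\to X_0$ that represent a basis, and let $K=(\Z P)^r$. Pull Wall's intersection and self-intersection forms \cite[Ch.~5]{W2} back to $K$, and call them $\lambda$ and $\mu$. The matrix of $\lambda$ has augmentation invertible over $\Z$.

\smallskip
\noindent\emph{The form presented by $\lambda$.}
Since $\dim BP\leq3\leq q+1$, the map $X_0\to BP$ has a homotopy section. With the chosen spheres it gives a map
$$
BP\vee\bigvee^rS^{q+1}\to X_0,
$$
which is an isomorphism on $\pi_1$ and on homology. By Wall's embedding theorem \cite{W1}, a $(2j-d+1)$-connected map from a finite $j$-complex to a $d$-manifold, with $j\leq d-3$, is homotopic to a homotopy equivalence onto a compact submanifold of codimension zero. We apply this with $j=q+1$ and $d=2q+2$, and call the submanifold $X_1$.

The closure of $X_0\setminus X_1$ is a homology cobordism between $M$ and $\partial X_1$. By Lemma \ref{lagr}, $\Bl(\partial X_1)$ is Witt equivalent to $\Bl(L)$, so it is metabolic. We have $H_q(X_1;\Z P)=0$ and $H_{q+1}(X_1;\Z P)=K$. Also $H_{q+1}(X_1,\partial X_1;\Z P)=K^*$, since $H^{q+1}(P;\Z P)=0$. Hence $\Bl(\partial X_1)$ is the form presented by $\lambda$.

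Explicitly, extend $\lambda$ to $\D\otimes K$, where it is nonsingular, and identify $K^*$ with $\{v:\lambda(v,K)\subset\Z P\}$. Up to sign, $\Bl(\partial X_1)$ is the reduction of $\lambda$ modulo $\Q P$ on $(K^*/K)\otimes\Q$.

\smallskip
\noindent\emph{A unimodular form.}
Let $V\subset K^*\otimes\Q$ be the preimage of a lagrangian. Then $V=\{v:\lambda(v,V)\subset\Q P\}$. Put $K'=V\cap K^*$. By Proposition \ref{gauss}, $K^*/K'$ is finitely presented of projective dimension at most one. So $K'$ is finitely generated and projective, hence stably free of rank $r$. The composite $K\subset K'\subset K^*$ becomes an isomorphism on applying $\Z\otimes_{\Z P}-$, and all three modules become $\Z^r$. Hence
\begin{equation}\label{same}
\Z\otimes K\cong\Z\otimes K' .
\end{equation}

By Lemma \ref{aug}, the matrix of $\lambda$ is invertible over every $\Op$. So the values of $\lambda$ on $K'$ lie in $\Q P\cap\Op$ for every $p$, that is, in $\Z P$. Every homomorphism $K'\to\Z P$ is given by pairing with some $v\in\D\otimes K$, and this $v$ lies in $V\cap K^*=K'$. Thus $\lambda$ is unimodular on $K'$.

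Since $P$ has no elements of order two, the value of a quadratic refinement on a vector $v$ is determined by $\lambda(v,v)$, apart from the coefficient of the identity element. That coefficient is determined by the augmentation. So the quadratic refinements of $\lambda$ correspond bijectively to those of its augmentation. By \eqref{same}, $\mu$ extends to $K'$.

\smallskip
\noindent\emph{Surgery.}
By Proposition \ref{acyclic} and the assembly isomorphism, the class of $K'$ lies in
$$
L_{2q+2}(\Z P)=L_{2q+2}(\Z)\oplus L_{2q+1}(\Z)^m=L_{2q+2}(\Z).
$$
We make it zero by taking the boundary connected sum of $X_0$ with a Milnor or Kervaire plumbing, at a point of the interior of $E$. This adds the same unimodular form to $K$ and $K'$. It replaces $M$ by $M\#\Sigma$, for a homotopy sphere $\Sigma$.

There is now a hyperbolic form $\mathbb H$ such that $(-K')\oplus\mathbb H$ is hyperbolic. After connected sums with copies of $S^{q+1}\times S^{q+1}$, the form $K$ is replaced by $K\oplus(-K')\oplus\mathbb H$. Take the direct sum of the graph of $K\subset K'$ and a free lagrangian of $\mathbb H$. This is a free submodule on which $\lambda$ and $\mu$ vanish. By \eqref{same}, a basis of it maps to a basis of a direct summand of half rank in $H_{q+1}(X_0)$.

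Since $q+1\geq3$, this basis is represented by disjoint framed embedded spheres \cite[Ch.~5]{W2}. Surgery on them kills $H_{q+1}$ and changes neither the other homology groups nor $\pi_1$. We obtain a manifold $X$ with $\pi_1(X)=P$ and with the homology of $BF$.

Attach the handles $\Delta_i\times D^2$ to $X$ along $\Delta_i\times S^1$. The meridians normally generate $P$, so the result is contractible. Its boundary is $S^{2q+1}\#\Sigma$ and its dimension is at least six. By the $h$-cobordism theorem it is the standard ball. The disks $\Delta_i\times0$ are disjoint and have exterior $X$. Their boundary is the link $L$, contained in an embedded disk of the boundary sphere. This proves Theorem \ref{main}.\qed

\section{Concordance groups of disk links}

Here we deduce the classification. Let $n=2q-1\geq3$. A \emph{disk link} is a proper submanifold of $D^{n+2}$ that consists of $m$ disks of dimension $n$ and has the standard trivial link as its boundary. Its \emph{closure} is obtained by adding the trivial disk link. The closure has preferred meridians, and every link with any choice of meridians arises in this way.

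Juxtaposition makes the set of concordance classes of disk links, relative to the boundary, into a group $\mathcal C_{n,m}$ \cite{LD}. Inverses are given by reflection. A disk link represents zero if and only if its closure is slice.

\begin{proof}[Proof of Theorem \ref{group}]
Let $\mathcal W$ be the direct limit of the groups $W(P)$ over all admissible $P$. By Propositions \ref{abelian} and \ref{induct}, it is a direct sum of Witt groups of finite-dimensional division algebras with involution over $\Q$, and each $W(P)$ embeds in it. The closure of a disk link defines an element $\Bl\in\mathcal W$.

The exterior of the closure is obtained from that of the disk link by adding cells of dimension $2q$, so the two have the same $H_q$. The exterior of a sum is the union of the two exteriors along a space homotopy equivalent to $BF$. Since $H_j(BF;\Q P)=0$ for $j\geq1$, the Mayer--Vietoris sequence splits $H_q$ as a direct sum. The summands are orthogonal, because a cycle in either exterior bounds a $\D$-chain in that exterior. So $\Bl$ is additive, and reflection changes its sign. By Theorem \ref{main}, it is a well-defined injective homomorphism $\mathcal C_{n,m}\to\mathcal W$.

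The Witt groups that occur in $\mathcal W$ are direct sums of cyclic groups of orders $2$, $4$, $8$ and $\infty$ \cite{Sh}. By Kulikov's theorem on subgroups of direct sums of cyclic groups, so is the countable group $\mathcal C_{n,m}$. It remains to see that each order occurs infinitely often when $m\geq2$.

Taking the first component splits off the knot concordance group. This group is $\Z^\infty\oplus(\Z/2)^\infty\oplus(\Z/4)^\infty$ \cite{L1}, which settles three of the orders. For the last one, consider the concordance group $C_n(F)$ of links equipped with a map $\pi\to F$ that sends meridians to the $x_i$. It contains $(\Z/8)^\infty$ \cite{Sh}. Its elements are represented by links for which $\pi\to F$ is an isomorphism, and these are added as disk links \cite{Ko}. By Lemma \ref{lagr}, $\Bl$ defines a homomorphism $C_n(F)\to W(F)$, and by the last sentence of Theorem \ref{main} it is injective. Its image lies in that of $\mathcal C_{n,m}$. So $\mathcal C_{n,m}$ contains $(\Z/8)^\infty$, and has infinitely many summands of order $8$.
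\end{proof}

For links without chosen meridians the result is as follows.

\begin{thm}\label{two}
Let $L_0,L_1\subset S^{2q+1}$ be links with $m$ components, with $q\geq2$. They are concordant if and only if their groups admit homomorphisms to a common admissible group $P$, sending $i$-th meridians to conjugates of $x_i$, such that $\Bl(L_0)$ and $\Bl(L_1)$ induce the same class in $W(P)$.
\end{thm}

\begin{proof}
Such homomorphisms induce isomorphisms on the finite lower central quotients. So their kernels are the subgroups $\pi_\omega$, and the induced forms are defined.

A concordance gives a homology cobordism between $M_{L_0}$ and $M_{L_1}$. Apply Lemma \ref{lagr} to it, with $P$ the admissible quotient of its fundamental group.

Conversely, let $P$ be given. It is finitely presented and normally generated by the $x_i$, with $H_1(P)=\Z^m$ and $H_2(P)=0$. By Kervaire's construction \cite{Ker}, it is the group of an $n$-dimensional link with meridians $x_i$. Adding the inverse of the corresponding disk link, we get a slice link $L'$ whose group maps onto $P$.

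Choose meridians for $L_j$, and meridians for $L'$ with the same images in $P$. The sum $L_j'$ of the corresponding disk links has closure concordant to $L_j$. Its group maps onto $P$, and its class in $W(P)$ is that of $L_j$. Now choose new meridians for this closure that map to the $x_i$. The two disk links obtained in this way have the same image in $\mathcal W$. By Theorem \ref{group} they are concordant, and hence so are $L_0$ and $L_1$.
\end{proof}

\end{document}
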